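\documentclass{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\rot}{\mathrm{rot}}
\newcommand{\intt}{\operatorname{int}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rmax}{\widetilde{\max}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Knotted balls in dynamically convex domains]{Knotted symplectic balls in dynamically convex domains in $\R^4$}
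\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the space of symplectic embeddings of a single ball into a dynamically convex domain in $\R^4$ can be disconnected. In fact, every finite planar graph is a homotopy retract of such a space, and the domain can be taken arbitrarily close to a round ball in the Hausdorff distance. The embeddings are distinguished by the point at which an exceptional sphere of the blow-up meets a divisor at infinity. They are constructed from a plurisubharmonic function associated with a rational plane curve of degree $k+1$ having a $k$-fold point.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic question about a symplectic manifold is whether any two symplectically embedded balls of the same size are isotopic. McDuff \cite{mcduff1991,mcduff2009} proved that this is so when the target is a four-dimensional ball or ellipsoid. Cristofaro-Gardiner \cite[Proposition 1.5]{cg} extended her result to all convex toric domains in $\R^4$. In the opposite direction, the camel theorem \cite{eg,mt,viterbo} says that a ball cannot be moved through a small hole in a wall, so uniqueness fails for general domains.

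Hofer, Wysocki and Zehnder \cite{hwz} isolated a symplectically invariant consequence of convexity, which they called dynamical convexity. It is enough for several of the main theorems on convex domains in $\R^4$. The Reeb flow on the boundary has a disk-like global surface of section \cite{hwz}, the cylindrical capacity is the least action of an unknotted orbit with self-linking number $-1$ \cite{edtmair}, and any two closed orbits link positively \cite{hs}. On the other hand, some dynamically convex domains are not symplectomorphic to convex ones \cite{ce}.

Here we prove that dynamical convexity does not imply uniqueness of embedded balls, not even for domains which are close to a round ball. We use the theory of pseudoholomorphic spheres in a rational surface containing the domain.

\subsection{The uniqueness of embedded balls}
For sources other than the ball, non-isotopic embeddings into convex domains were found by Floer, Hofer and Wysocki \cite{fhw} and by Gutt and Usher \cite{gu}. Spaces of embeddings of several balls can have complicated higher homotopy, see \cite{akp} and the references there. For one ball in a domain of $\R^4$, the examples of non-uniqueness known to us are of camel type: the domain has a narrow waist. The model of such a waist is the neck of an energy level just above a saddle-center. It carries a closed orbit of Conley-Zehnder index $2$, and this is exactly what dynamical convexity forbids. We are thus led to the following question.
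\begin{itemize}
\item[-] If $X\subset\R^4$ is dynamically convex, is the space of symplectic embeddings of a ball into the interior of $X$ connected?
\end{itemize}
We answer it in the negative. In our examples the role of the waist is played by closed orbits which are $(k,k+1)$-torus knots of rotation number $k$. These orbits are compatible with dynamical convexity for every $k\geq2$. They obstruct the motion of a ball through holomorphic curves which pass $k$ times through its center.

\subsection{Basic concepts and main result}
Identify $\R^4$ with $\C^2$. Let $\omega_0$ be the standard symplectic form and let $\lambda_0$ be its radial primitive. The closed ball of capacity $t$ is
\[
B(t)=\{z\in\C^2:\pi|z|^2\leq t\}.
\]
A \emph{star-shaped domain} is a compact domain $X\subset\C^2$ whose boundary is smooth and transverse to the radial vector field. Then $\lambda_0$ restricts to a contact form on $\partial X$.

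\begin{definition}[Hofer, Wysocki and Zehnder]
A star-shaped domain $X$ is \emph{dynamically convex} if all closed Reeb orbits on $\partial X$ have Conley-Zehnder index at least $3$.
\end{definition}

Denote by $\Emb(t,X)$ the space of symplectic embeddings $B(t)\to\intt X$, with the $C^\infty$-topology. A space $P$ is a \emph{homotopy retract} of a space $\mathcal E$ if there are continuous maps $P\to\mathcal E\to P$ whose composition is homotopic to the identity. Graphs are not assumed to be connected.

\begin{theorem}\label{thm:main}
Let $k\geq2$ be an integer and let $P$ be a non-empty finite planar graph. There exist a dynamically convex domain $X\subset\R^4$ with
\[
B(k-1)\subset X\subset B(k+1)
\]
and a number $t\in(k-\frac1k,k)$ such that $P$ is a homotopy retract of $\Emb(t,X)$.

Moreover, if $\psi_p$ denotes the embedding assigned to $p\in P$, and $p,p'$ lie in different components of $P$, then no compactly supported symplectomorphism $F$ of $\intt X$ satisfies $F\circ\psi_p=\psi_{p'}$.
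\end{theorem}

\begin{remark}
We do not claim that these domains are convex, or symplectomorphic to convex domains. The same question for convex domains in $\R^4$ is not settled here.
\end{remark}

The proof borrows three ideas. The domain is obtained by twisting a periodic Reeb flow inside an invariant solid torus, in the spirit of the examples of Abbondandolo, Bramham, Hryniewicz and Salom\~ao \cite{abhs}. Balls are produced from K\"ahler potentials with a logarithmic pole, following McDuff and Polterovich \cite{mp} and Witt Nystr\"om \cite{wn}. As in the proof of the camel theorem \cite{eg,mt}, the obstruction to an isotopy comes from the monotonicity lemma for holomorphic curves.

\subsection{An application}
Take for $P$ the disjoint union of $N$ points and a bouquet of $N$ circles, let $k$ be large, and rescale by $k^{-1/2}$. We obtain the following consequence of Theorem \ref{thm:main}.

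\begin{corollary}
For every $N\geq 1$ and $\epsilon\in(0,1)$ there exist a dynamically convex domain $X$ with $B(1-\epsilon)\subset X\subset B(1+\epsilon)$ and a number $t\in(1-\epsilon,1)$ such that $\Emb(t,X)$ has more than $N$ path components. The fundamental group of one of them contains a free group of rank $N$.
\end{corollary}

The linearized Reeb flow on the boundary of our domains rotates at a uniformly positive rate, see Lemma \ref{lem:dc}. By a theorem of Hryniewicz and Salom\~ao \cite[Theorem 1.4]{hs}, these flows are therefore right-handed in the sense of Ghys. So right-handedness does not imply uniqueness of balls either.

\subsection{An example}
Let $k=2$. The regular Reeb orbits on the ellipsoid $\{2\pi|x|^2+3\pi|y|^2=6\}$ are trefoils of action $6$. We push the boundary inwards along a solid torus of such orbits, until a family of trefoils of action slightly larger than $3$ appears. We then perturb this family so that its action is largest along a prescribed graph $P$. The resulting domain sits in a six-fold blow-up $M$ of $\C P^2$. The balls in Theorem \ref{thm:main} have capacity close to $3/2$. They are distinguished by the position of an anticanonical sphere in $M$ with a double point at the center of the ball. Its algebraic model is the nodal cubic $y^2=(x+1)^2(x-2)$.

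\section{Preliminaries}

In this section we collect the facts about rotation numbers, exceptional spheres and K\"ahler potentials which are used later.

\subsection{The rotation number}
Let $X$ be a star-shaped domain. The quotient of $T\partial X$ by the Reeb direction has a global oriented trivialization, unique up to homotopy. For a closed Reeb orbit $\gamma$, let $\rot(\gamma)$ be the mean number of turns per period made by a vector under the linearized flow, measured in this trivialization. It does not depend on the time parametrization. If $\rot(\gamma)>1$, then the Conley-Zehnder index of $\gamma$ is at least $3$, whether or not $\gamma$ is degenerate; see \cite[Section 3]{hwz}.

\subsection{Exceptional spheres}
A homology class in a closed symplectic $4$-manifold is \emph{exceptional} if it is represented by an embedded symplectic sphere of self-intersection $-1$.

\begin{theorem}[Pinsonnault {\cite[Lemma 1.2]{pins}}]\label{thm:pins}
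Let $(M,\omega)$ be a closed symplectic $4$-manifold which is not diffeomorphic to $\C P^2\#\overline{\C P^2}$. An exceptional class whose area is minimal among all exceptional classes is represented by an embedded $J$-holomorphic sphere, for every $\omega$-tame $J$.
\end{theorem}

By positivity of intersections this sphere is unique.

Consider an iterated symplectic blow-up of $\C P^2$, with its standard basis $H,E_i$. Write $(d;m_1,m_2,\dots)$ for the class $dH-\sum m_iE_i$. The set of exceptional classes does not depend on the sizes of the blow-ups. It is invariant under permutations of the $m_i$ and under the Cremona move, which adds $d-m_1-m_2-m_3$ to each of $d,m_1,m_2,m_3$; see \cite{mp} and \cite[Proposition 1.2.12]{msch}. The Cremona move takes $(d;d-1,1^{\times 2d})$ to $(d-1;d-2,1^{\times(2d-2)})$, up to zero entries. Since $(1;1,1)$ is exceptional, it follows that
\begin{equation}\label{eq:jonq}
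(d;d-1,1^{\times2d})\ \text{ is exceptional for every } d\geq1.
\end{equation}

We also use the following form of the blow-up \cite[Section 5]{mp}. Let $\psi:B(t)\to M$ be a symplectic embedding, let $J$ be $\omega$-compatible with $J=\psi_*i$ on $\psi(B(t))$, and let $0<t_0<t$. The complex blow-up of $(M,J)$ at $\psi(0)$ carries a symplectic form which is compatible with the lift of $J$ and agrees with $\omega$ outside $\psi(B(t))$. With this form it is a symplectic blow-up of $M$ of size $t_0$.

\subsection{K\"ahler potentials}
Put $d^c=\frac{i}{4\pi}(\bar\partial-\partial)$, so that $dd^c(\pi|z|^2)=\omega_0$. We abbreviate plurisubharmonic to psh. Let $\rmax$ be a regularized maximum: a smooth convex function of two variables, non-decreasing in each, which commutes with adding a constant and equals $\max$ when its arguments differ by at least $1$. It preserves the class of psh functions and the class of strictly psh functions.

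\begin{lemma}\label{lem:pole}
Let $\Phi$ be smooth and strictly psh on $\C^2$. Let $\Psi$ be smooth and psh on $\C^2\setminus\{z_0\}$. Assume that $\Psi\leq t_1\log|z-z_0|^2+O(1)$ near $z_0$, and that $\Psi-\Phi\to-\infty$ at infinity. Then $B(t)$ embeds symplectically into $(\C^2,dd^c\Phi)$ for every $t<t_1$.
\end{lemma}

This is a version of the constructions in \cite{mp,wn}. A proof is given in Appendix \ref{app:pole}. To return to the standard form we need the recognition theorem for $\R^4$.

\begin{theorem}[Gromov \cite{gromov}, McDuff; see {\cite[Theorem 9.4.2]{ms}}]\label{thm:gm}
Let $(Z,d\lambda)$ be a compact connected exact symplectic $4$-manifold such that $\lambda|_{\partial Z}$ is a positive contact form. Suppose that there are a star-shaped domain $W'\subset\C^2$ and a diffeomorphism $\iota:\partial Z\to\partial W'$ with $\iota^*\lambda_0=\lambda|_{\partial Z}$. Then $Z$ embeds symplectically into every neighborhood of $W'$.
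\end{theorem}

This is the cited theorem applied to the exact manifold $Z\cup_\iota(\C^2\setminus\intt W')$.

\section{Proof of main result}

Fix $k\geq 2$ and put
\[
n=k+1,\qquad m=kn.
\]
All constants below are chosen in the order in which they appear. The only exception is a small number $\delta>0$, which is chosen last. No other constant depends on $\delta$.

\subsection{A cone of torus knots}
The function
\[
T=k\pi|x|^2+n\pi|y|^2
\]
generates the circle action $\theta\cdot(x,y)=(e^{2\pi ik\theta}x,e^{2\pi in\theta}y)$, $\theta\in\R/\Z$. The quotient $\Sigma=\{T=1\}/S^1$ is a sphere with two cone points. The form $\alpha_0=\lambda_0|_{\{T=1\}}$ is a connection form, and $d\alpha_0$ descends to an area form on $\Sigma$ of total area $1/m$.

Choose numbers $1>A>c_1>\dots>c_n>0$ such that $1,c_1,\dots,c_n$ are linearly independent over $\Q$, and put
\[
r=m-\sum_{j=1}^nc_j.
\]
As the $c_j$ tend to $1$, the number $r$ decreases to $k^2-1$. We take the $c_j$ so close to $1$ that
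\begin{equation}\label{eq:c}
k^2-1<r<k^2,\qquad m-\sum_jc_j^2>\Big(\frac rk\Big)^2,\qquad \frac{nr}{k}<r+nc_n.
\end{equation}
In the limit the last two inequalities read $k^2-1>(k^2-1)^2/k^2$ and $m-n/k<m$, so this is possible. Fix levels $T_1,T_2,T_3$ with
\begin{equation}\label{eq:levels}
\frac{nr}k<T_1<T_2<T_3:=r+nc_n<m.
\end{equation}
Since $m-r<nA$, we can also fix $\epsilon\in(0,1)$ such that $s:=n-\epsilon$ satisfies
\begin{equation}\label{eq:s}
m-r<sA.
\end{equation}

Let $\Delta\subset\Sigma$ be a closed disk of area $A/m$ which avoids the cone points. Choose polar coordinates $(a,\varphi)\in[0,A]\times\R/\Z$ on $\Delta$, and a trivialization of the circle bundle over $\Delta$, such that $\alpha_0=d\theta+\frac am\,d\varphi$. Let $\CC\subset\C^2\setminus\{0\}$ be the cone over the preimage of $\Delta$. On $\CC$ put $b=Ta/m$. Then
\[
\lambda_0=T\,d\theta+b\,d\varphi,\qquad \CC=\{0\leq b\leq AT/m\}.
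\]
We also use the functions
\[
\mu=r-T+nb,\qquad w=\sqrt{b/\pi}\;e^{2\pi i(\varphi+n\theta)}.
\]
Thus $(\mu,\theta,w)$ are coordinates on $\CC$, we have $b=\pi|w|^2$, and
\begin{equation}\label{eq:omega}
\omega_0=-d\mu\wedge d\theta+\tfrac i2\,dw\wedge d\bar w.
\end{equation}

For small $\delta>0$ define
\begin{equation}\label{eq:W}
\begin{aligned}
W_\delta&=\{T\leq T_1\}\setminus\{z\in\CC:T>r-\delta+sb\}\\
&=\{T\leq T_1\}\setminus\{z\in\CC:\mu<\delta+\epsilon b\}.
\end{aligned}
\end{equation}
By \eqref{eq:s}, the set removed from $\{T\leq T_1\}$ stays away from $\partial\CC$. Since $T-sb$ is homogeneous, $W_\delta$ and its interior are invariant under radial contractions.

\begin{proposition}\label{prop:ball}
If $\delta$ is small and $t<(r-\delta)/k$, then $B(t)$ embeds symplectically into $\intt W_\delta$.
\end{proposition}

The proof is found in Appendix \ref{app:ball}. From now on
\[
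t=\frac{r-2\delta}{k},
\]
and $\psi:B(t)\to\intt W_\delta$ is a symplectic embedding. By \eqref{eq:c}, we have $k-\frac1k<t<k$ for small $\delta$.

\subsection{The domain and the family of balls}
Fix $q>0$ so small that $r+nq<T_1$ and that
\[
Q=\{b\leq q,\ 0\leq\mu\leq q\}
\]
lies in the interior of $\CC$. Realize $P$ as a piecewise linear graph in the disk $\{\pi|w|^2<q/100\}$. Let $V$ be an open neighborhood of $P$, with closure in this disk, which admits a retraction $\Pi:V\to P$.

Let $\vartheta:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,q/2]$ and supported in $(-\infty,q)$. For $p\in P$ let $\ell_p(w)$ be the linear Hamiltonian whose time-one map is the translation by $p$. Let $\tau_p$ be the time-one map of the Hamiltonian
\[
\vartheta(\mu)\,\vartheta(b)\,\ell_p(w)
\]
on $Q$, extended by the identity to $W_\delta\setminus Q$. By \eqref{eq:omega}, $\tau_p$ preserves $\mu$. It translates $w$ by $p$ on the set $\{b\leq q/8,\ \mu\leq q/2\}$.

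Put $\eta_0=\epsilon q/8$. A point of $W_\delta\cap Q$ with $\mu\leq\eta_0$ has $b\leq q/8$, by \eqref{eq:W}. Hence
\begin{equation}\label{eq:tauW}
\tau_p(W_\delta)\cap Q\subset\big\{\mu\geq\min(\eta_0,\ \delta+\epsilon\pi|w-p|^2)\big\}.
\end{equation}

Choose a smooth function $f_0:\C\to[0,1]$ which vanishes near $P$ and equals $1$ outside $V$. Choose $\eta>0$ so small that
\begin{equation}\label{eq:eta}
\begin{gathered}
\eta<\min\big(\eta_0,\ r-(k^2-1),\ sA-(m-r)\big),\qquad \eta f_0\leq\epsilon\pi\dist(\cdot,P)^2,\\
\eta\,\|D^2f_0\|\leq\pi,\qquad \eta\,|b\,\partial_bf_0|<r-\eta .
\end{gathered}
\end{equation}
For $0\leq\delta<\eta$ put
\[
f_\delta=\frac\delta2+\Big(\eta-\frac\delta2\Big)f_0\quad\text{if }\delta>0,
\]
and use the function $\eta f_0$ in its place if $\delta=0$. We write $f$ for this function in both cases.

Finally, choose a smooth, concave, non-decreasing function $g$ on $[0,AT_2/m]$ such that
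\begin{itemize}
\item $g(b)=r-\eta+nb$ whenever $r-\eta+nb\leq(T_1+T_2)/2$;
\item $g(b)=T_2$ near $b=AT_2/m$.
\end{itemize}
It exists because $r-\eta+nAT_2/m>T_2$, which follows from $m-r+\eta<nA$ and $T_2<m$. Note that $0\leq g'\leq n$. Define
\begin{equation}\label{eq:X}
X_\delta=\{T\leq T_2\}\setminus\{z\in\CC:T>g(b)+\eta-f(w)\}.
\end{equation}
We write $X=X_\delta$ for $\delta>0$. The following properties are immediate:
\begin{equation}\label{eq:Xprops}
X\cap Q=\{\mu\geq f(w)\}\cap Q,\qquad \mu\geq\delta/2\ \text{ on }X\cap\CC,\qquad X\subset X_0.
\end{equation}
Moreover $\{T\leq r-\eta\}\subset X\subset\{T\leq m\}$. Since $r-\eta>k^2-1$ and $k\pi|z|^2\leq T\leq n\pi|z|^2$, this gives
\begin{equation}\label{eq:pinch}
B(k-1)\subset X\subset B(k+1).
\end{equation}

\begin{lemma}\label{lem:dc}
The set $X$ is a dynamically convex star-shaped domain. Moreover, there are constants $C_1,C_2>0$ such that, in a global trivialization, the linearized Reeb flow on $\partial X$ turns every non-zero vector by at least $C_1\tau-C_2$ in time $\tau\geq0$.
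\end{lemma}

The proof is found in Appendix \ref{app:dc}.

\begin{lemma}\label{lem:inside}
For every $p\in P$ we have $\tau_p(W_\delta)\subset\intt X$.
\end{lemma}

\begin{proof}
By \eqref{eq:eta}, we have $f\leq\eta<\eta_0$ and $f(w)\leq\delta/2+\epsilon\pi|w-p|^2$. Together with \eqref{eq:tauW} and \eqref{eq:Xprops}, this proves the inclusion inside $Q$.

Outside $Q$ the map $\tau_p$ is the identity. Every point of $W_\delta$ has $T\leq T_1<T_2$. A point of $(W_\delta\cap\CC)\setminus Q$ has $b>q$ or $\mu>q$, so it has $\mu>\epsilon q>\eta$. Therefore
\[
T<\min\big(r-\eta+nb,\ (T_1+T_2)/2\big)\leq g(b).
\]
Since $f\leq\eta$, the point lies in $\intt X$.
\end{proof}

We have obtained a continuous map
\[
P\to\Emb(t,X),\qquad p\mapsto\psi_p:=\tau_p\circ\psi.
\]
It remains to construct a left homotopy inverse.

\subsection{A rational surface containing the domain}

\begin{proposition}\label{prop:M}
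There is a symplectic manifold $(M,\omega)$, independent of $\delta$, with the following properties.
\begin{itemize}
\item[(i)] $M$ is an iterated blow-up of $\C P^2$ at $2n$ points, with standard basis $H,E_1,\dots,E_{2n}$. The class $C_0=nH-\sum_iE_i$ has area $r$.
\item[(ii)] We have $[\omega]^2>(r/k)^2$, and $\omega$ is injective on $H_2(M;\Z)$.
\item[(iii)] $M$ contains the set $\{T<T_3\}\setminus\{z\in\CC:\mu<0\}$, with the $\theta$-circles $\{\mu=0,\ w=\mathrm{const}\}$ collapsed to points.
\item[(iv)] The collapsed circles form an open disk, with coordinate $w$, in an embedded symplectic sphere $E$ of class $E_{2n}$. The rest of $E$ lies outside the set in {\rm(iii)}.
\end{itemize}
\end{proposition}

\begin{proof}
Choose $1>d_1>\dots>d_n$ close to $1$, such that the numbers $1,c_j,d_j$ are linearly independent over $\Q$. Put $h=(m+\sum d_j)/n$, and note that $h>\sum d_j$. Write $I_1=\pi|x|^2$ and $I_2=\pi|y|^2$.

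Start with $\C P^2$ with lines of area $h$, whose moment triangle is $\{I_1,I_2\geq0,\ I_1+I_2\leq h\}$. Perform $n$ toric blow-ups of sizes $d_1,\dots,d_n$, each time at the upper end of what remains of the edge $I_1+I_2=h$. The $j$-th blow-up imposes the inequality
\[
(j-1)I_1+jI_2\leq jh-(d_1+\dots+d_j).
\]
For $j=n$ this is $T\leq m$. As the $d_j$ tend to $1$, the resulting Delzant polygon converges to the triangle $\{T\leq m\}$, and its last edge fills out the side $\{T=m\}$. The moment image of $\CC\cap\{T\leq m\}$ avoids the two ends of this side. So, for $d_j$ close to $1$, the resulting toric manifold $M'$ contains $\{T\leq T_3\}$. It also contains $\CC\cap\{T\leq m\}$, with the orbits of the circle action collapsed along $T=m$.

The latter piece carries a torus action with moment map $(T,b)$. It has a fixed point at $(T,b)=(m,0)$. Perform $n$ further toric blow-ups in this piece, of sizes $c_1,\dots,c_n$, each time at the fixed point on $\{b=0\}$. They impose the inequalities
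\[
T\leq m-(c_1+\dots+c_j)+jb,\qquad j=1,\dots,n.
\]
Since $c_1<A$, the blow-ups take place in the interior of $\CC$. Let $M$ be the result.

The last inequality is $\mu\geq0$. The corresponding edge is $\{\mu=0,\ 0\leq b\leq c_n\}$, and it is the image of a sphere $E$ of class $E_{2n}$. This edge ends at the level $T=T_3$, and the other new edges lie in $\{T\geq T_3\}$. This proves (iii) and (iv).

The classes $H,E_1,\dots,E_{2n}$ have areas $h,d_1,\dots,d_n,c_1,\dots,c_n$. These numbers are linearly independent over $\Q$, and
\[
\omega(C_0)=nh-\sum d_j-\sum c_j=r.
\]
Finally, $[\omega]^2=h^2-\sum d_j^2-\sum c_j^2$ tends to $m-\sum c_j^2$ as the $d_j$ tend to $1$. So (ii) follows from \eqref{eq:c}.
\end{proof}

By \eqref{eq:Xprops}, the domain $X$ is a subset of $M\setminus E$. Using the coordinate $w$, we regard $P$ and $V$ as subsets of $E$. The image of $X_0$ in $M$ is compact and meets $E$ only inside $V$.

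Fix an $\omega$-compatible almost complex structure $J_0$ on $M$ for which $E$ is holomorphic. Distances in $M$ are measured with the metric $\omega(\cdot,J_0\cdot)$.

\begin{definition}
An \emph{admissible pair} $(\psi',J)$ consists of an embedding $\psi'\in\Emb(t,X)$ and an $\omega$-compatible almost complex structure $J$ on $M$ such that $J=\psi'_*i$ on $\psi'(B(t))$ and $J=J_0$ outside $\intt X$.
\end{definition}

The two conditions on $J$ are convex conditions on the associated Riemannian metric. Polar decomposition turns any metric satisfying them into an admissible $J$. Nearby embeddings differ by small diffeomorphisms supported in $\intt X$, which can be chosen continuously. So a partition of unity on $\Emb(t,X)$ gives a continuous choice $\psi'\mapsto J(\psi')$ of admissible structures. By convexity, any two continuous choices over the same family of embeddings are homotopic through admissible pairs.

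For an admissible pair, let $\tilde M$ be the blow-up of $M$ at $\psi'(0)$ of size
\[
t_0=\frac{r-3\delta}{k}<t.
\]
Denote by $\tilde J$ the lift of $J$ and by $E_0$ the new exceptional class. By \eqref{eq:jonq}, the class
\[
C=C_0-kE_0=nH-kE_0-E_1-\dots-E_{2n}
\]
is exceptional. Its area is $r-kt_0=3\delta$, and $C\cdot E_{2n}=1$.

\begin{lemma}\label{lem:min}
If $\delta$ is small, then $C$ has minimal area among the exceptional classes of $\tilde M$.
\end{lemma}

\begin{proof}
Identify $H_2(\tilde M;\Z)$ with the fixed lattice $H_2(M;\Z)\oplus\Z E_0$, and let $L_\delta$ be the area functional. It extends continuously to $\delta=0$, where $L_0(E_0)=r/k$. By Proposition \ref{prop:M}(ii), $L_0$ has positive square. The intersection form has signature $(1,2n+1)$, so it is negative definite on $\ker L_\delta$, uniformly for small $\delta$. Hence there is a finite set $\mathcal F$, independent of small $\delta$, containing every integral class $B$ with $B^2=-1$ and $|L_\delta(B)|\leq1$.

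Suppose that $B=B'-jE_0\in\mathcal F$, with $B'\in H_2(M;\Z)$, satisfies $L_0(B)=0$. Then $\omega(kB'-jC_0)=0$, so $kB'=jC_0$ by Proposition \ref{prop:M}(ii). Thus $B$ is proportional to $C$, and $B^2=-1$ gives $B=\pm C$. Therefore, for small $\delta$, every class $B\neq\pm C$ of square $-1$ has $|L_\delta(B)|>3\delta$. Exceptional classes have positive area, and the lemma follows.
\end{proof}

\subsection{The position of the exceptional sphere}
By Lemma \ref{lem:min} and Theorem \ref{thm:pins}, the class $C$ is represented by a unique embedded $\tilde J$-holomorphic sphere $S$. The sphere $E$ is also $\tilde J$-holomorphic, and $S\cdot E=1$. So $S$ meets $E$ in exactly one point, which we denote by
\[
\ev(\psi',J)\in E.
\]

\begin{lemma}\label{lem:cont}
The map $\ev$ is continuous on the space of admissible pairs.
\end{lemma}

\begin{proof}
Let $(\psi'_i,J_i)\to(\psi',J)$. There are diffeomorphisms $F_i\to\mathrm{id}$, supported in $\intt X$, with $F_i\circ\psi'=\psi'_i$. The structures $F_i^*J_i$ are standard on $\psi'(B(t))$. They lift to the fixed blow-up $\tilde M$, where they converge to $\tilde J$. The spheres of the pairs $(\psi_i',J_i)$ become spheres $S_i\subset\tilde M$ of class $C$, with the same intersection points with $E$.

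By Gromov compactness, every subsequence of $S_i$ has a further subsequence converging to a nodal $\tilde J$-holomorphic curve of class $C$. Since $C\cdot C<0$, positivity of intersections shows that $S$ is a component of the limit. Comparing areas, we see that there are no other non-constant components. Hence $S_i\cap E$ converges to $S\cap E$.
\end{proof}

Fix $\varrho_0>0$ such that $V$ contains the $\varrho_0$-neighborhood of $P$ in the $w$-plane.

\begin{proposition}\label{prop:loc}
If $\delta$ is small, then the following hold for every admissible pair $(\psi',J)$.
\begin{itemize}
\item[(i)] $\ev(\psi',J)\in V$.
\item[(ii)] If $\psi'=\psi_p$ and $J=J_0$ outside $\tau_p(W_\delta)$, then $|\ev(\psi_p,J)-p|<\varrho_0$.
\end{itemize}
\end{proposition}

\begin{proof}
The compact sets $E\setminus V$ and $X_0$ are disjoint in $M$. By \eqref{eq:tauW}, for every $\delta$ the set $\tau_p(W_\delta)$ misses
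\[
\big\{z\in Q:\mu<\min(\eta_0,\epsilon\pi|w-p|^2)\big\}.
\]
The image of this set in $M$ is a neighborhood of $\{w\in\overline V:|w-p|\geq\varrho_0\}\subset E$, of a size which is uniform in $p\in P$. Hence there is a number $\varrho>0$, independent of $\delta$ and $p$, such that
\begin{itemize}
\item every $\varrho$-ball in $M$ centered on $E\setminus V$ is disjoint from $X$;
\item every $\varrho$-ball in $M$ centered at a point $w\in V$ with $|w-p|\geq\varrho_0$ is disjoint from $\tau_p(W_\delta)$.
\end{itemize}
By the monotonicity lemma \cite{gromov}, there is $\hbar>0$, depending only on $(M,\omega,J_0)$ and $\varrho$, with the following property. A non-constant $J_0$-holomorphic curve which is properly mapped into a $\varrho$-ball and passes through its center has area at least $\hbar$.

Take $3\delta<\hbar$. If (i) or (ii) fails, then on the $\varrho$-ball centered at $S\cap E$ we have $\tilde J=J_0$, and the symplectic form of $\tilde M$ equals $\omega$ there. So $S$ has area at least $\hbar$. This is impossible, because its area is $3\delta$.
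\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $\delta>0$ small enough for all the statements above. By Lemma \ref{lem:dc} and \eqref{eq:pinch}, $X$ is dynamically convex and lies between $B(k-1)$ and $B(k+1)$. By Lemma \ref{lem:cont} and Proposition \ref{prop:loc}(i), the formula
\[
\mathcal R(\psi')=\Pi\big(\ev(\psi',J(\psi'))\big)
\]
defines a continuous map $\mathcal R:\Emb(t,X)\to P$.

Choose a metric $\mathsf g$ on $W_\delta$ which makes $\psi$ an isometric embedding of the Euclidean ball. Choose a cut-off function $\kappa$ with compact support in $\intt W_\delta$ and equal to $1$ on $\psi(B(t))$. Put $\kappa_p=\kappa\circ\tau_p^{-1}$, and apply polar decomposition to
\[
\kappa_p\,(\tau_p)_*\mathsf g+(1-\kappa_p)\,\omega(\cdot,J_0\cdot).
\]
This gives a continuous family of admissible pairs $(\psi_p,J_p)$ with $J_p=J_0$ outside $\tau_p(W_\delta)$. The family is homotopic to $(\psi_p,J(\psi_p))$. So $p\mapsto\mathcal R(\psi_p)$ is homotopic to $p\mapsto\Pi(\ev(\psi_p,J_p))$. By Proposition \ref{prop:loc}(ii), the segment from $p$ to $\ev(\psi_p,J_p)$ lies in $V$. Applying $\Pi$ to these segments, we conclude that $p\mapsto\mathcal R(\psi_p)$ is homotopic to the identity of $P$.

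Now let $F$ be a compactly supported symplectomorphism of $\intt X$ with $F\circ\psi_p=\psi_{p'}$. Extend it by the identity to $M$. Then $(\psi_{p'},F_*J_p)$ is admissible. The map $F$ lifts to a pseudoholomorphic diffeomorphism between the two blow-ups. It preserves the class $C$, because $X$ is contractible and so $F$ acts trivially on $H_2(M)$. Hence
\[
\ev(\psi_{p'},F_*J_p)=\ev(\psi_p,J_p).
\]
The pairs $(\psi_{p'},F_*J_p)$ and $(\psi_{p'},J_{p'})$ are joined by a path of admissible pairs. So $p$ and $p'$ lie in the same component of $V$, and hence in the same component of $P$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:pole}}\label{app:pole}

We may assume that $z_0=0$. Fix $t<t_2<t_1$. Replace $\Psi$ by $(1-\epsilon')\Psi+\epsilon'\Phi$, with $\epsilon'>0$ so small that $(1-\epsilon')t_1>t_2$. Then $\Psi$ is strictly psh, $\Psi-\Phi$ still tends to $-\infty$ at infinity, and $\Psi-t_2\log|z|^2\to-\infty$ at $0$.

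For $0<\tau\leq1$ put
\[
\Phi_\tau=t_2\log(\tau^2+|z|^2)-C_1,
\]
where $C_1$ is so large that $\Phi_\tau<\Psi-1$ on $\{|z|=1\}$ for all such $\tau$. There is $\varrho\in(0,1)$, independent of $\tau$, such that $\Phi_\tau>\Psi+1$ on $\{0<|z|\leq\varrho\}$. Define $\Phi'=\rmax(\Phi_\tau,\Psi)$ on $\{|z|\leq1\}$ and $\Phi'=\Psi$ elsewhere. This function is smooth and strictly psh on $\C^2$.

For large $C_2$, the strictly psh function $\Phi''=\rmax(\Phi',\Phi-C_2)$ equals $\Phi_\tau$ on $\{|z|\leq\varrho\}$. It equals $\Phi-C_2$ outside a compact set. Moser's argument, applied to the linear interpolation, shows that $dd^c\Phi''$ is diffeomorphic to $dd^c\Phi$. Finally, the ball $\{|z|\leq\varrho\}$ with the Fubini-Study form $dd^c\Phi_\tau$ is symplectomorphic to $B\big(t_2\varrho^2/(\tau^2+\varrho^2)\big)$. This contains $B(t)$ when $\tau$ is small.
\qed

\section{Proof of Proposition \ref{prop:ball}}\label{app:ball}

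Put $r_1=r-\delta$ and $b_*=(T_1-r_1)/s$, so that $r_1+sb_*=T_1$. By \eqref{eq:s}, for small $\delta$ we have
\begin{equation}\label{eq:bstar}
\frac{b_*}{T_1}<\frac Am<\frac1m,\qquad\text{and hence}\qquad r_1>(m-s)b_*.
\end{equation}
We construct a K\"ahler form on $\C^2$ which contains $B(t)$, and all of whose compact subsets embed into $\intt W_\delta$.

\subsection*{The potential}
Let $\C^*$ act on $\C^2\setminus\{0\}$ by $\zeta\cdot(x,y)=(\zeta^kx,\zeta^ny)$. The quotient is identified with $\Sigma$. Define $\sigma$ by $\sigma=0$ on the unit sphere and $\sigma(\zeta\cdot z)=\sigma(z)+\log|\zeta|^2$. Then $d^c\sigma$ is a connection form for the circle action, and $\Omega=dd^c\sigma$ is pulled back from $\Sigma$. It is an area form on $\Sigma$, because the unit sphere is strictly pseudoconvex.

The function
\[
\chi=\log|y^k-x^n|^2-m\sigma
\]
descends to $\Sigma$ and is bounded above. It is smooth except at one regular point $K\in\Sigma$, where it equals $\log|\xi|^2$ plus a smooth function, in a holomorphic coordinate $\xi$ centered at $K$. Away from $K$ we have $dd^c\chi=-m\Omega$. Put
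\[
v=s\sigma+\chi,\qquad v_+=\max(v,0).
\]

Choose a smooth function $\gamma:\R\to\R$ with $\gamma''>0$, $\gamma(0)=3$, $\gamma'(-\infty)=r_1/2$ and $\gamma'(+\infty)=r_1$. Let $\Phi_0=\rmax(\gamma(\sigma),|z|^2)$ on the unit ball and $\Phi_0=\gamma(\sigma)$ outside it. Then $\Phi_0$ is smooth and strictly psh on $\C^2$. Choose a smooth convex function $\beta$ with $\beta=0$ on $(-\infty,0]$ and $\beta'=1$ on $[1,\infty)$, and put
\[
\Phi=\Phi_0+b_*\,\beta(v-C_3).
\]
This function is smooth on $\C^2$. By \eqref{eq:bstar}, we can take the constant $C_3$ so large that $\sigma>0$ and $\gamma'(\sigma)>(m-s)b_*$ wherever $v\geq C_3$. On that set
\[
dd^c\Phi=\gamma''\,d\sigma\wedge d^c\sigma+\big(\gamma'-(m-s)b_*\beta'\big)\Omega+b_*\beta''\,dv\wedge d^cv>0.
\]
So $\Phi$ is strictly psh. As $\sigma\to+\infty$ we have
\begin{equation}\label{eq:growth}
\Phi=r_1\sigma+b_*v_++o(\sigma),\qquad 0\leq v_+\leq s\sigma+O(1).
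\end{equation}

\subsection*{The ball}
Put $u=x+1$ and
\[
G=y^k+nu^k-u^n.
\]
This polynomial vanishes to order $k$ at $z_0=(-1,0)$. The terms in $x^k$ cancel, so $G-(y^k-x^n)$ is a polynomial in $x$ of degree at most $k-1$. Note that
\[
k(k-1)<m-s<k^2.
\]
Since $\log|y^k-x^n|^2=(m-s)\sigma+v$, on $\{\sigma\geq0\}$ we obtain
\[
\log|u|^2\leq k\sigma+O(1),\qquad\log|y|^2\leq n\sigma+O(1),
\]
\[
\log|G|^2\leq(m-s)\sigma+v_++O(1).
\]

Fix $t<t_1<r_1/k$. Choose $e_1,e_2>0$ with $ke_1+e_2=t_1$. Since $(m-s)t_1/k<kt_1<r_1$, we can take $e_2$ so small that
\begin{equation}\label{eq:e}
(m-s)e_1+ne_2<r_1.
\end{equation}
Define
\[
\Psi_1=t_1\log|u|^2,\qquad\Psi_2=e_1\log|G|^2+e_2\log|y|^2,\qquad\Psi=\rmax(\Psi_1,\Psi_2).
\]
On $\{u=0\}$ we have $G=y^k$, so $z_0$ is the only common pole of $\Psi_1$ and $\Psi_2$. Thus $\Psi$ is smooth and psh away from $z_0$, and $\Psi\leq t_1\log|z-z_0|^2+O(1)$ near $z_0$.

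Since $kt_1<r_1$, we get from \eqref{eq:growth} that $\Psi_1-\Phi\to-\infty$ at infinity. Moreover,
\[
\Psi_2-\Phi\leq\big((m-s)e_1+ne_2-r_1\big)\sigma+(e_1-b_*)v_++o(\sigma).
\]
The right-hand side is affine in $v_+$, so it suffices to examine $v_+=0$ and $v_+=s\sigma$. In the first case the coefficient of $\sigma$ is negative by \eqref{eq:e}. In the second case it equals
\[
me_1+ne_2-r_1-sb_*=nt_1-T_1,
\]
which is negative by \eqref{eq:levels}. Hence $\Psi-\Phi\to-\infty$. By Lemma \ref{lem:pole}, $B(t)$ embeds symplectically into $(Z_R,dd^c\Phi)$ for all large $R$, where $Z_R=\{\sigma\leq R\}\cup\{0\}$.

\subsection*{The boundary of $Z_R$}
On $\partial Z_R$ we have $d^c\Phi=\hat T\,d^c\sigma+\hat b\,d^c\chi$, where
\begin{equation}\label{eq:hat}
\hat b=b_*\,\beta'(sR+\chi-C_3),\qquad\hat T=\gamma'(R)+s\hat b.
\end{equation}
The ratio $\nu=\hat b/\hat T$ is a non-decreasing function of $\chi$, and it vanishes near $K$. Its maximum tends to $b_*/T_1$ as $R\to\infty$. So $\nu<A/m$ for large $R$, by \eqref{eq:bstar}. The form
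\[
\alpha=\frac{d^c\Phi}{\hat T}=d^c\sigma+\nu\,d^c\chi
\]
is a connection form on $\partial Z_R$, with curvature
\[
d\alpha=(1-m\nu)\,\Omega+\nu'(\chi)\,d\chi\wedge d^c\chi>0.
\]
In particular, $d^c\Phi=\hat T\alpha$ is a positive contact form on $\partial Z_R$.

The function $\hat b$ is locally constant outside the set $\{0\leq sR+\chi-C_3\leq1\}\subset\Sigma$. For large $R$ this set is a small annulus around $K$, foliated by the level circles of $\chi$. Let $D\ni K$ be the disk bounded by one of these circles, and let $\nu_D$ be the value of $\nu$ on $\partial D$. By Stokes' theorem,
\begin{equation}\label{eq:area}
\int_Dd\alpha=\int_D\Omega+\nu_D\Big(1-m\int_D\Omega\Big)\geq\nu_D.
\end{equation}
For large $R$ all these areas are smaller than $A/m$, since $\int_D\Omega\to0$.

The forms $d\alpha$ and $d\alpha_0$ have the same total area. By Moser's argument there is an area-preserving orbifold diffeomorphism $(\Sigma,d\alpha)\to(\Sigma,d\alpha_0)$, isotopic to the identity, which maps each of these disks $D$ onto a disk $\{a\leq\mathrm{const}\}\subset\Delta$. Since $H^1(\Sigma;\R)=0$, it lifts to an equivariant diffeomorphism $\iota_0:\partial Z_R\to\{T=1\}$ with $\iota_0^*\alpha_0=\alpha$. Put $\iota=\hat T^{1/2}\iota_0$. Then $\iota^*\lambda_0=d^c\Phi|_{\partial Z_R}$, and the image of $\iota$ is the boundary of a star-shaped domain $W'$.

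On $\partial W'$ we have $T=\hat T<T_1$. At the points of $\partial W'\cap\CC$ we have $a/m\geq\nu$. Over the annulus this is \eqref{eq:area}, and elsewhere it follows because $\nu$ is zero inside the annulus and constant outside it. Hence $b=Ta/m\geq\hat b$, and \eqref{eq:hat} gives
\[
T=\gamma'(R)+s\hat b<r_1+sb.
\]
Thus $\partial W'\subset\intt W_\delta$, and therefore $W'\subset\intt W_\delta$. By Theorem \ref{thm:gm}, $Z_R$ embeds symplectically into $\intt W_\delta$, and so does $B(t)$.
\qed

\section{Proof of Lemma \ref{lem:dc}}\label{app:dc}

Since $g$ is concave and $g(0)>0$, the ratio $g(b)/b$ is decreasing. It equals $m/A$ at $b=AT_2/m$. Hence the solid torus
\[
Y=\{T=g(b)+\eta-f(w),\ b\leq AT_2/m\}
\]
lies in $\CC$. A collar of $\partial Y$ in $Y$ lies in the ellipsoid $\{T=T_2\}$, and $\partial X$ is the union of $Y$ and $\{T=T_2\}\setminus\CC$. So $\partial X$ is smooth.

The Liouville vector field on $\CC$ is $T\partial_T+b\partial_b$. It is transverse to $Y$ because, by concavity and \eqref{eq:eta},
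\[
(g-bg')+(\eta-f)+b\,\partial_bf\geq(r-\eta)-\eta\,|b\,\partial_bf_0|>0.
\]
Thus $X$ is a star-shaped domain.

Outside $Y$ the Reeb flow is that of the ellipsoid. Its simple closed orbits have rotation numbers $k+n$ (the regular orbits), $1+n/k$ and $1+k/n$. All of these are larger than $1$.

The solid torus $Y$ is invariant, and $(\theta,w)$ are coordinates on it. It is a level set of the function $(T-nb)+\mathcal H(w)$, where
\[
\mathcal H(w)=nb-g(b)+f(w).
\]
By \eqref{eq:omega}, after a positive time change the Reeb flow on $Y$ has $\dot\theta=1$, and $w$ follows the Hamiltonian flow of $\mathcal H$. We measure the rotation of the linearized flow in the frame given by the coordinate $w$. There are two invariant regions.
\begin{itemize}
\item On $\{b\leq q\}$ we have $\mathcal H=f+\mathrm{const}$, and $\|D^2f\|\leq\pi$ by \eqref{eq:eta}. So every vector makes at least $-\tau/2$ turns in time $\tau$.
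\item On $\{b\geq q\}$ the function $\mathcal H$ depends only on $b$. The flow rotates each circle by $n-g'(b)\geq0$ turns per unit time, and so it rotates the tangent vectors to the circle at the same rate. Any other vector never becomes tangent to the circle. So every vector makes at least $-1/2$ turns in any positive time.
\end{itemize}

The group $H_1(Y;\Z)$ is generated by the $\theta$-circle. Hence there is an integer $j_0$ such that passing from the $w$-frame to a global trivialization adds $j_0$ turns for each turn of $\theta$, up to a bounded error. To compute $j_0$, take a regular orbit of the ellipsoid in the collar of $\partial Y$. It makes one turn in $\theta$. Its rotation number is $n$ in the $w$-frame, because $g'=0$ there, and $k+n$ in a global trivialization. So $j_0=k$.

It follows that a closed orbit $\gamma\subset Y$ which makes $j\geq1$ turns in $\theta$ satisfies
\[
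\rot(\gamma)\geq j\Big(k-\frac12\Big)\geq\frac32.
\]
Hence $X$ is dynamically convex. The same estimates show that along any trajectory in $Y$ every vector makes at least $(k-\frac12)\tau-O(1)$ turns in time $\tau$. Reeb time is comparable to this time, and on the ellipsoid the rotation also grows linearly. This proves the last assertion.
\qed

\begin{thebibliography}{99}

\bibitem{abhs}
A.~Abbondandolo, B.~Bramham, U.~L. Hryniewicz, and P.~A.~S. Salom\~ao.
\newblock Systolic ratio, index of closed orbits and convexity for tight contact forms on the three-sphere.
\newblock {\em Compositio Mathematica}, 154:2643--2680, 2018.

\bibitem{akp}
S.~Anjos, J.~K\k{e}dra, and M.~Pinsonnault.
\newblock Embedding more than 8 symplectic balls in $\C P^2$.
\newblock {\em arXiv:2605.24161}, 2026.

\bibitem{ce}
J.~Chaidez and O.~Edtmair.
\newblock 3D convex contact forms and the Ruelle invariant.
\newblock {\em Inventiones mathematicae}, 229:243--301, 2022.

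\bibitem{cg}
D.~Cristofaro-Gardiner.
\newblock Symplectic embeddings from concave toric domains into convex ones.
\newblock {\em Journal of Differential Geometry}, 112:199--232, 2019.

\bibitem{edtmair}
O.~Edtmair.
\newblock Disk-like surfaces of section and symplectic capacities.
\newblock {\em Geometric and Functional Analysis}, 34, 2024.

\bibitem{eg}
Y.~Eliashberg and M.~Gromov.
\newblock Convex symplectic manifolds.
\newblock In {\em Proceedings of Symposia in Pure Mathematics 52, Part 2}, pages 135--162. American Mathematical Society, 1991.

\bibitem{fhw}
A.~Floer, H.~Hofer, and K.~Wysocki.
\newblock Applications of symplectic homology I.
\newblock {\em Mathematische Zeitschrift}, 217:577--606, 1994.

\bibitem{gromov}
M.~Gromov.
\newblock Pseudo holomorphic curves in symplectic manifolds.
\newblock {\em Inventiones mathematicae}, 82:307--347, 1985.

\bibitem{gu}
J.~Gutt and M.~Usher.
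\newblock Symplectically knotted codimension-zero embeddings of domains in $\R^4$.
\newblock {\em Duke Mathematical Journal}, 168:2299--2363, 2019.

\bibitem{hwz}
H.~Hofer, K.~Wysocki, and E.~Zehnder.
\newblock The dynamics on three-dimensional strictly convex energy surfaces.
\newblock {\em Annals of Mathematics}, 148:197--289, 1998.

\bibitem{hs}
U.~L. Hryniewicz and P.~A.~S. Salom\~ao.
\newblock Right-handedness on strictly convex energy levels and a conjecture of Ghys.
\newblock {\em arXiv:2612.41346}.

\bibitem{mcduff1991}
D.~McDuff.
\newblock Blow ups and symplectic embeddings in dimension 4.
\newblock {\em Topology}, 30:409--421, 1991.

\bibitem{mcduff2009}
D.~McDuff.
\newblock Symplectic embeddings of 4-dimensional ellipsoids.
\newblock {\em Journal of Topology}, 2:1--22, 2009.

\bibitem{mp}
D.~McDuff and L.~Polterovich.
\newblock Symplectic packings and algebraic geometry.
\newblock {\em Inventiones mathematicae}, 115:405--429, 1994.

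\bibitem{ms}
D.~McDuff and D.~Salamon.
\newblock {\em $J$-holomorphic curves and symplectic topology}.
\newblock American Mathematical Society, second edition, 2012.

\bibitem{msch}
D.~McDuff and F.~Schlenk.
\newblock The embedding capacity of 4-dimensional symplectic ellipsoids.
\newblock {\em Annals of Mathematics}, 175:1191--1282, 2012.

\bibitem{mt}
D.~McDuff and L.~Traynor.
\newblock The 4-dimensional symplectic camel and related results.
\newblock In {\em Symplectic Geometry}, LMS Lecture Note Series 192, pages 169--182. Cambridge University Press, 1993.

\bibitem{pins}
M.~Pinsonnault.
\newblock Maximal compact tori in the Hamiltonian group of 4-dimensional symplectic manifolds.
\newblock {\em Journal of Modern Dynamics}, 2:431--455, 2008.

\bibitem{viterbo}
C.~Viterbo.
\newblock Symplectic topology as the geometry of generating functions.
\newblock {\em Mathematische Annalen}, 292:685--710, 1992.

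\bibitem{wn}
D.~Witt Nystr\"om.
\newblock Okounkov bodies and the K\"ahler geometry of projective manifolds.
\newblock {\em arXiv:1510.00510}, 2015.

\end{thebibliography}

\end{document}
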